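\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,times}

\newcommand{\disk}{\mathbb{D}}
\newcommand{\word}{\mathbf{c}}
\newcommand{\be}{\begin{enumerate}}
\newcommand{\ee}{\end{enumerate}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{Stein surfaces and genus two Lefschetz fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W$ be a compact Stein surface. We show that $W$ is deformation equivalent to the total space of a positive allowable Lefschetz fibration whose fiber has genus two. The proof is an algorithm which converts a fibration of any genus into one of genus two. It treats the old fiber as a ribbon in the boundary of the new fibration, cut into pairs of pants which lie on different pages, and transfers the vanishing cycles one at a time. As an application, every compact Stein surface embeds smoothly in a complex projective surface fibered by curves of genus two.
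\end{abstract}

\maketitle

\section{Introduction}

\subsection{Lefschetz fibrations and Stein structures}

A \emph{Stein surface} will mean a compact, connected Stein domain of complex dimension two. We consider Stein surfaces up to deformation equivalence. By \cite{CE}, this amounts to considering 4-dimensional Weinstein domains up to diffeomorphism and Weinstein homotopy. We write $W\simeq W'$ for this relation.

Let $\Sigma$ be a compact, connected, oriented surface with non-empty boundary. A \emph{word} in $\Sigma$ is a sequence $\word=(c_{1},\dots,c_{m})$ of homologically non-trivial simple closed curves. Realize the $c_{j}$ as Legendrian knots on successive pages of the open book on $\partial(\Sigma\times\disk^{2})$, and attach a Weinstein 2-handle along each. The result $X(\Sigma;\word)$ is the total space of a \emph{positive allowable Lefschetz fibration}, or \emph{PALF}, with fiber $\Sigma$ and vanishing cycles $c_{j}$. Its boundary is supported by an open book with page $\Sigma$. The \emph{genus} of the PALF is the genus of $\Sigma$.

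The following is due to Loi-Piergallini \cite{LP} and Akbulut-Ozbagci \cite{AO}. For the version which keeps track of the Stein structure, see \cite{Plam} and \cite[Theorem 1.10]{GP}.

\begin{thm}\label{Thm:Exist}
Every Stein surface is deformation equivalent to some $X(\Sigma;\word)$.
\end{thm}

In the proofs of this theorem, the genus of $\Sigma$ grows with the complexity of a chosen presentation of the Stein surface. The same is true of Avdek's algorithm \cite{Avdek} for placing a Legendrian link on a page. Some genus is really needed:

\begin{thm}[Etnyre \cite{Etnyre:Planar}]
A symplectic filling of a contact manifold with a planar supporting open book has $b_{2}^{+}=0$. In particular, a Stein surface with $b_{2}^{+}>0$ has no PALF of genus zero.
\end{thm}

This leads to the 4-dimensional counterpart of the support genus problem of \cite{Etnyre:Planar, EO}: \emph{are there Stein surfaces which require PALFs of arbitrarily large genus?}

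\begin{rmk}
Fibrations of small genus have been constructed for special families. Tanaka finds genus one PALFs on the traces of positive twist knots and $(2,2n+1)$-torus knots \cite{Tanaka1}. For traces of alternating knots he finds PALFs whose genus is the number of white regions of a diagram \cite{Tanaka2}.

In dimension three, Orbegozo Rodriguez and Stenhede \cite{OS} show that the support genus of a connected sum is at most the largest support genus of a summand. Genus one open books for Boothby-Wang bundles are constructed in \cite{Seifert}. However, a supporting open book of $\partial W$ need not extend to a PALF on $W$, or on any other filling \cite{BEV, Wand}. Bounds on the support genus therefore do not answer the question above.
\end{rmk}

\subsection{From fibrations of any genus to fibrations of genus two}

Our main result answers this question in the negative.

\begin{thm}\label{Thm:Main}
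Every Stein surface is deformation equivalent to the total space of a positive allowable Lefschetz fibration of genus two.
\end{thm}

For example, a coordinate function gives the Milnor fiber of $x^{d}+y^{d}+z^{d}$ a fibration of genus $\frac{1}{2}(d-1)(d-2)$. By Theorem \ref{Thm:Main}, it also has one of genus two, for every $d$. The complexity is moved into the number of boundary components of the fiber, which we do not try to control. We do not address whether two can be replaced by one.

Combining Theorem \ref{Thm:Main} with a theorem of Auroux \cite{Auroux}, we obtain the following.

\begin{cor}\label{Cor:Embed}
Every Stein surface embeds smoothly, preserving orientation, in a complex projective surface which admits a holomorphic fibration over $\mathbb{CP}^{1}$ with general fiber of genus two.
\end{cor}

\subsection{Ribbons which leave the page}

We take from Avdek's \emph{ribbon moves} \cite[\S 6]{Avdek} the following idea. A word in a ribbon surface determines a surgery link near that surface, and the mapping class group of the ribbon can be used on this link whether or not the ribbon is a page. As in Algorithm 1 of \cite{Avdek}, we work with the Lickorish generators.

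Let $W=X(S;\word)$, where $S$ has large genus. We place $S$ as a ribbon in the boundary of a genus two PALF, in the form of a \emph{staircase}. This is a chain of pairs of pants, each embedded in its own page, joined by steep annuli. Then we proceed as follows:
\be
\item A page between two steps meets the staircase only in one or two circles. Stabilizing on this page moves the lower steps relative to the upper ones. Without raising the genus, we can make any two consecutive steps fit side by side in one page.
\item Each Lickorish curve lies in two consecutive steps. Hence we can recut the staircase so that the last curve of $\word$ bounds a step.
\item The corresponding knot then lies on a genus two page, and its handle becomes a Lefschetz handle of the genus two fibration. We repeat with the shorter word.
\ee

Staircases are introduced in Section \ref{Sec:Stair}. Section \ref{Sec:Separate} carries out (1), and Section \ref{Sec:Alg} contains the algorithm.

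\section{Notation and basic tools}

We assume familiarity with Weinstein handles \cite{CE, Weinstein} and with open books \cite{Etnyre:Lectures, Giroux}.

\subsection{Conventions}

A right-handed Dehn twist about $v$ is denoted $D_{v}$. The monodromy of an open book is its first return map.

We view a page $\Sigma$ as a closed surface $\widehat{\Sigma}$ with some small disks removed, and call these disks \emph{holes}. To \emph{split a hole} is to attach a 1-handle with both feet on its boundary. This replaces the hole by two holes and preserves the genus. If a curve or arc in $\widehat{\Sigma}$ passes once through a hole, we can split that hole so that the curve passes between the two new holes. It then runs once over the new handle.

A \emph{Liouville form} on $\Sigma$ is a 1-form $\beta$ with $d\beta>0$ on $\Sigma$ and $\beta>0$ along $\partial\Sigma$.

\begin{lemma}\label{Lemma:Extend}
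Let $G\subset\Sigma$ be a graph, meeting $\partial\Sigma$ transversely, such that every component of $\Sigma\setminus G$ meets $\partial\Sigma$. Any germ along $G$ of a 1-form satisfying the two inequalities above extends to a Liouville form on $\Sigma$.
\end{lemma}

\begin{proof}
Remove a thin neighborhood of $G$. Extend the germ along $\partial\Sigma$, making it so large that its integral over the boundary of each remaining region is positive. In each region choose an area form which has this total area and agrees with the differential of the germ near the boundary. The germ extends to a primitive of this area form.
\end{proof}

In particular, there is a Liouville form vanishing along any given non-separating curve or properly embedded arc.

\subsection{Handles and open books}\label{Sec:Facts}

A \emph{Giroux form} for an open book is a contact form $\alpha$ which is positive on the binding and has $d\alpha>0$ on the pages. Let $X$ be a PALF with fiber $\Sigma$, and give $\partial X$ the induced open book. We use three standard facts, for which see \cite{Etnyre:Lectures, Gay, Giroux, GP}.

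\be
\item[(F1)] The space of Giroux forms is weakly contractible. By Gray's theorem, we may therefore use any Giroux form to describe the contact boundary of $X$.
\item[(F2)] Let $v$ be a Legendrian knot in a page. Attaching a Weinstein 2-handle along $v$ gives a PALF with fiber $\Sigma$. The new open book is obtained by cutting along that page and regluing by $D_{v}$. It has a Giroux form which agrees with the old one outside a small neighborhood of $v$.
\item[(F3)] Attaching a 1-handle to $\Sigma$ attaches a Weinstein 1-handle to $X$ at two points of the binding. Suppose that these points are the ends of a Legendrian arc $a$ in a page, and let $v$ be the union of $a$ with the core of the new handle of the page. Then the 2-handle along $v$ cancels the 1-handle, and the cancellation is supported near $a$. This operation is \emph{stabilization} along $v$.
\ee

\subsection{Ribbons and their links}\label{Sec:Ribbons}

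By a \emph{ribbon} for a contact form $\alpha$ we mean a compact, oriented, embedded surface $R$ on which $\lambda=\alpha|_{R}$ is a Liouville form. These are the Liouville hypersurfaces of \cite{Avdek:Liouville}. The Reeb flow identifies a neighborhood of $R$ with $((-\delta,\delta)\times R,\,dz+\lambda)$.

A word $\word=(c_{1},\dots,c_{k})$ in $R$ determines a Legendrian link in this neighborhood, as follows. In the completion $R^{\infty}$ of $R$, each $c_{j}$ is isotopic to a curve on which $\lambda$ is exact, and this curve is unique up to Hamiltonian isotopy. Lift these curves to Legendrian knots in $\mathbb{R}\times R^{\infty}$, with each knot entirely above the previous one. Then shrink the link into $(-\delta,\delta)\times R$ by the contact isotopy
\begin{equation*}
(z,x)\mapsto(e^{-s}z,\phi^{-s}(x)),
\end{equation*}
where $\phi$ is the Liouville flow. Compare \cite[\S 6.1]{Avdek} and \cite{Stenhede}.

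When $R\subset\partial X$, we write $X[R;\word]$ for the domain obtained by attaching Weinstein handles along this link. It has the following properties.
\be
\item[(R1)] The link may be placed in an arbitrarily small neighborhood of $R$.
\item[(R2)] Deforming $(\alpha,R)$ through ribbons does not change $X[R;\word]$. Indeed, the completions in such a family are identified by a family of exact symplectomorphisms \cite[Proposition 11.8]{CE}, so the link changes by a Legendrian isotopy.
\item[(R3)] If $\lambda$ vanishes along $c_{k}$, then the last component may be taken to be a small positive Reeb push-off of $c_{k}$. The other components may then be placed arbitrarily closer to $R$.
\ee

We say that $R\subset\partial X$ is \emph{standard} if the pair $(X,R)$ is deformation equivalent to $(R\times\disk^{2},R\times\{1\})$. In this case $X[R;\word]\simeq X(R;\word)$ for every word $\word$.

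\subsection{Graphical surfaces}

Identify an interval of pages, with a small neighborhood of the binding removed, with $\Sigma\times I$. The coordinate $t$ on $I$ increases in the direction of the Reeb flow.

\begin{defn}
An embedding $(\pi,h):R\rightarrow\Sigma\times I$ of a compact oriented surface is \emph{graphical} if
\be
\item $\pi$ is an orientation preserving immersion into the interior of $\Sigma$,
\item $\partial R=\partial_{-}R\sqcup\partial_{+}R$, where $\partial_{-}R$ and $\partial_{+}R$ are the sets on which $h$ is minimal and maximal, and $dh\neq 0$ along $\partial R$, and
\item each of the two multicurves $\pi(\partial_{\pm}R)$ has connected complement in $\Sigma$.
\ee
\end{defn}

\begin{lemma}\label{Lemma:Graph}
Let $R\subset\partial X$ be a graphical surface.
\be
\item For every Liouville form $\beta$ on $\Sigma$, there is a Giroux form for which $R$ is a ribbon and which equals $dt+\epsilon\beta$ on $\Sigma\times[\min h+\eta,\max h-\eta]$. Here $\epsilon,\eta>0$ are arbitrarily small.
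\item The domain $X[R;\word]$ does not depend on the Giroux form used to make $R$ a ribbon. It is unchanged by isotopies through graphical surfaces. The same holds for the property of being standard.
\ee
\end{lemma}

\begin{proof}
Choose oriented coordinates $(r,\theta)$ on a collar of $\partial R$, with $r$ increasing outward and $h=h(r)$. By Lemma \ref{Lemma:Extend} there are Liouville forms $\beta_{\pm}$ on $\Sigma$ which equal $(C+r)d\theta$ near $\pi(\partial_{\pm}R)$. Take $C$ so large that $\beta_{\pm}$ and $\beta_{\pm}-\beta$ are positive on $\partial_{\theta}$ there.

Let $\beta_{t}$ interpolate linearly and monotonically from $\beta_{-}$ to $\beta$ in the lowest $\eta$ of the range of $h$, and from $\beta$ to $\beta_{+}$ in the highest $\eta$. For small $\epsilon$, the Thurston-Winkelnkemper construction \cite{TW} extends $\alpha=dt+\epsilon\beta_{t}$ to a Giroux form.

Away from the collars we have $d\alpha|_{R}=\epsilon\pi^{*}d\beta>0$. On the collars,
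\begin{equation*}
d\alpha(\partial_{r},\partial_{\theta})=\epsilon\left(d\beta_{t}(\partial_{r},\partial_{\theta})+h'(r)\dot{\beta}_{t}(\partial_{\theta})\right).
\end{equation*}
The first term is positive. The two factors of the second are both non-negative at the top and both non-positive at the bottom. Along $\partial_{\pm}R$ we have $\alpha=\epsilon\beta_{\pm}>0$. This proves (1).

For (2), suppose that $R$ is a ribbon for two Giroux forms $\alpha_{0}$ and $\alpha_{1}$. We recall the usual path joining them \cite{Etnyre:Lectures, Giroux}. Let $\mu$ be the angular form of the open book, cut off in a neighborhood of the binding which misses $R$. The forms $\alpha_{j}+K\mu$ are Giroux forms for all $K\geq 0$. For large $K$, so are their convex combinations.

Now $d\mu=0$ on $R$, and $\mu$ vanishes along $\partial R$ because each boundary circle lies in a page. Hence $R$ is a ribbon along the whole path, and (R2) applies. Being a ribbon is an open condition, so the claim about isotopies follows from this and (1).
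\end{proof}

\section{Staircases}\label{Sec:Stair}

From now on, $\Sigma$ has genus two and any positive number of holes.

\subsection{The surface $S$}\label{Sec:Surface}

Fix $g\geq 2$ and let $S$ have genus $g$ and two boundary circles. Write $S$ as a chain of pairs of pants $P_{1},\dots,P_{2g}$ with
\begin{equation*}
\partial P_{i}=H_{i-1}\cup H_{i}.
\end{equation*}
Here $H_{i}$ is one circle for even $i$ and two circles for odd $i$, and $\partial S=H_{0}\cup H_{2g}$. Thus $P_{i}\cup P_{i+1}$ is a twice-holed torus for odd $i$ and a four-holed sphere for even $i$. Put $S_{i}=P_{1}\cup\dots\cup P_{i}$.

Draw $S$ in the usual way, with its $g$ handles in a row and a boundary circle at each end. An arc along the top of the picture joins $H_{0}$ to $H_{2g}$ and meets each $H_{i}$ once. Cutting along it leaves a surface $F\subset S$ of genus $g$ with connected boundary.

The Lickorish curves of $F$ are
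\be
\item the circle of $H_{2j-1}$ which lies in $F$, for $1\leq j\leq g$,
\item a curve dual to it in $P_{2j-1}\cup P_{2j}$, for $1\leq j\leq g$, and
\item a curve in $P_{2j}\cup P_{2j+1}$ joining handle $j$ to handle $j+1$, for $1\leq j<g$.
\ee
Each lies in the interior of some $P_{i}\cup P_{i+1}$. Their Dehn twists generate the mapping class group of $F$, which acts transitively on non-separating curves. See \cite{Lickorish} and \cite[\S\S 1.3, 4.4]{FM}.

\begin{defn}
A \emph{staircase} is an orientation preserving immersion $\pi$ of $S$ into the interior of $\Sigma$ such that, for every $i$, the restriction $\pi|_{P_{i}}$ is an embedding and $\Sigma\setminus\pi(P_{i})$ is connected. Staircases with domain $S_{k}$ are defined in the same way.
\end{defn}

Note that the complement of $\pi(P_{i})$ in $\widehat{\Sigma}$ is again a pair of pants. Since $\pi$ is an immersion, $\pi(P_{i})$ and $\pi(P_{i+1})$ approach $\pi(H_{i})$ from opposite sides. Away from $\pi(H_{i})$ they may overlap in a complicated way.

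Define $h:S\rightarrow[0,2g+1]$ to equal $i$ on $P_{i}$ outside thin collars of the $H_{j}$, and to increase from $j$ to $j+1$ across the collar of $H_{j}$. As $\pi$ is injective on each level set of $h$, the map $(\pi,h)$ is a graphical embedding. By Lemma \ref{Lemma:Graph} we may make the collars thinner whenever we like.

\begin{defn}
A \emph{staircase diagram} $(X,\pi,\word)$ consists of a genus two PALF $X$, a staircase $\pi$ placed in an interval of pages of $\partial X$ by $(\pi,h)$, and a word $\word$ in $S$. The diagram \emph{presents} the Stein surface $X[S;\word]$.
\end{defn}

A diagram with empty word presents $X$ itself.

\subsection{Moves on staircase diagrams}

\begin{prop}\label{Prop:Moves}
Let $(X,\pi,\word)$ be a staircase diagram, with $\word=(c_{1},\dots,c_{k})$, and let $1\leq i<2g$. Each of the following moves produces a staircase diagram presenting the same Stein surface.
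\be
\item \emph{(Isotopy.)} Let $\psi$ be a diffeomorphism of $\Sigma$ which is isotopic to the identity relative to a neighborhood of $\pi(H_{i})$. Replace $\pi$ by $\psi\circ\pi$ on $S_{i}$.
\item \emph{(Stabilization.)} Split a hole of $\Sigma$. Let $v$ be a simple closed curve which runs once over the new handle and is disjoint from $\pi(H_{i})$. Stabilize $X$ along $v$, and replace $\pi$ by $D_{v}\circ\pi$ on $S_{i}$.
\item \emph{(Recutting.)} Suppose that $\pi$ embeds $P_{i}\cup P_{i+1}$, and let $\tau$ be a diffeomorphism of $S$ supported in the interior of $P_{i}\cup P_{i+1}$. Replace $\pi$ by $\pi\circ\tau$ and each $c_{j}$ by $\tau^{-1}(c_{j})$.
\item \emph{(Transfer.)} Suppose that $c_{k}$ is a curve in the interior of $P_{2}$ parallel to a circle of $H_{1}$. Add $v=\pi(c_{k})$ to $X$ as a vanishing cycle, replace $\pi$ by $D_{v}\circ\pi$ on $S_{2}$, and delete $c_{k}$ from $\word$.
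\ee
\end{prop}

\begin{proof}
Each move changes the image of each $P_{j}$ by a diffeomorphism of the page. In (3), this is the extension of $\pi\tau\pi^{-1}$ from $\pi(P_{i}\cup P_{i+1})$ by the identity, applied for $j=i,i+1$. So the new map is a staircase. We must check that the Stein surface is unchanged.\\

\noindent\textbf{Isotopy.} This is an isotopy through graphical surfaces, so Lemma \ref{Lemma:Graph}(2) applies.\\

\noindent\textbf{Stabilization.} Let $a$ be the arc in which $v$ meets the old page. Apply Lemma \ref{Lemma:Graph}(1) to a form $\beta$ vanishing along $a$. Then $a\times\{i+\frac{1}{2}\}$, prolonged radially to the binding, is a Legendrian arc. Its page meets the ribbon only in $\pi(H_{i})$, so the arc misses the ribbon.

By (F3) and (R1), we may stabilize along this arc, and cancel the two new handles, away from the link of $\word$. Hence the Stein surface presented is unchanged.

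The new open book is reglued by $D_{v}$ at the level $i+\frac{1}{2}$. Extend the product coordinates from above this level to the whole interval of pages. In these coordinates, the part of the ribbon below the level projects by $D_{v}\circ\pi$.\\

\noindent\textbf{Recutting.} We may assume that the support of $\tau$ misses the collars of $H_{i-1}$ and $H_{i+1}$. The embedding $(\pi\tau,h\tau)$ with the word $\tau^{-1}(\word)$ describes the original ribbon and link in a new parametrization. Consider
\begin{equation*}
(\pi\tau,h_{s}),\qquad h_{s}=(1-s)\,h\tau+s\,h,\qquad s\in[0,1].
\end{equation*}
On the support of $\tau$ the function $h_{s}$ takes values in $[i,i+1]$, and elsewhere it equals $h$. The set $h_{s}^{-1}[i,i+1]$ lies in $P_{i}\cup P_{i+1}$, where $\pi\tau$ is injective. So this is an isotopy through graphical surfaces, ending at $(\pi\tau,h)$.\\

\noindent\textbf{Transfer.} We may assume that $h=2$ along $c_{k}$. The curve $v$ is non-separating, so we can apply Lemma \ref{Lemma:Graph}(1) to a form $\beta$ vanishing along $v$. Then $c_{k}$ is Legendrian, and the Reeb field near its level is $\partial_{t}$.

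By (R3), the last component of the link is $v\times\{2+\delta\}$ for a small $\delta>0$. This knot lies in a page. It misses the ribbon, as $v$ is disjoint from $\pi(H_{2})$. Attach its handle first. By (F2) the result is a PALF with the same fiber, in whose boundary the ribbon and the rest of the link remain. The same change of coordinates as above gives the new map $\pi$.
\end{proof}

\subsection{A standard staircase}

\begin{prop}\label{Prop:Start}
There is a genus two PALF $X$ whose boundary contains a staircase which is a standard ribbon.
\end{prop}

\begin{proof}
Given a ribbon $R\subset\partial X$ and two points of $\partial R$, one can attach a band $B$ to $R$ and the Weinstein 1-handle $B\times\disk^{2}$ to $X$ at these points. This takes the pair $(R\times\disk^{2},R)$ to $((R\cup B)\times\disk^{2},R\cup B)$, and so takes standard ribbons to standard ribbons.

Let $S_{0}$ be a collar of $H_{0}$. Then $S_{k+1}$ is obtained from $S_{k}$ by attaching one band to its upper boundary. We construct standard staircases with domain $S_{k}$ by induction.

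For $k=0$, stabilize $S_{0}\times\disk^{2}$ three times, away from $S_{0}\times\{1\}$, so that the fiber has genus two and the core of $S_{0}$ is non-separating. Tilt $S_{0}\times\{1\}$ slightly to make it graphical.

Suppose that $S_{k}$ has been constructed, and let $H\subset\Sigma$ be the image of its upper boundary. Choose an arc $a$ in $\widehat{\Sigma}$ which meets $H$ only at its ends, and leaves $H$ on the side away from $S_{k}$. If $H$ is one circle, choose $a$ to be non-separating in $\widehat{\Sigma}\setminus H$. If $H$ is two circles, let $a$ join them. In both cases a neighborhood of $H\cup a$ is a pair of pants with connected complement.

Route $a$ through exactly one hole and split that hole, so that $a$ runs once over a new handle of the page. Let $X'$ be the resulting genus two PALF. It is $X$ with a Weinstein 1-handle attached.

In the proof of Lemma \ref{Lemma:Graph}(1), we may prescribe the top form $\beta_{+}$ along all of $H\cup a$ and on the new handle. Choose it to have the form of a 2-dimensional Weinstein handle attached to $H$, with core $a$ and with its saddle point at the center of the new handle of the page. Flatten $S_{k}$ near its upper boundary, and add a thin band along $a$ in the top page. The result is a ribbon $S_{k+1}\subset\partial X'$.

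The feet of the 1-handle of $X'$ are joined to $\partial S_{k}$ by the two Legendrian arcs $a\cap\Sigma$. Sliding the feet back along these arcs shows that $(X',S_{k+1})$ is obtained from $(X,S_{k})$ by the operation of the first paragraph. So $S_{k+1}$ is standard.

Finally, push a collar of its upper boundary slightly upward, making it graphical. Take $P_{k+1}$ to be the union of the band with the upper half of the old top collar. It projects injectively and lies above the rest of the surface. We can therefore adjust its height function, through graphical surfaces, to that of a staircase.
\end{proof}

\section{Separating consecutive steps}\label{Sec:Separate}

The recutting move requires two consecutive pairs of pants to be embedded together. In this section we show that this can always be arranged. The arguments concern only curves on surfaces.

Each twist that we use must run over a new handle, and so creates a new hole. To keep these holes out of the way, we create them inside a small disk.

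In the next two lemmas, $Y$ is obtained by cutting $\Sigma$ along some circles, $b$ is a hole of $\Sigma$, and $N\subset\widehat{\Sigma}$ is a small disk around $b$. We regard $b$ as a marked point when we speak of curves passing through it. An \emph{$N$-move} consists of splitting a hole inside $N$ and applying $D_{v}$, where $v\subset Y$ is a simple closed curve running once over the new handle.

\subsection{Moving arcs}

\begin{lemma}\label{Lemma:Arc}
Suppose that $Y$ is connected and planar. Let $A$ and $B$ be two of its boundary circles, distinct from each other and from $b$. Let $\sigma\subset Y$ be an embedded arc from $A$ to $B$, and let $\sigma^{*}$ be an embedded arc from $A$ to $B$ which passes through $b$. Then $N$-moves and isotopies take $\sigma$ to an arc which agrees with $\sigma^{*}$ outside $N$. During isotopies, endpoints may slide along $A$ and $B$.
\end{lemma}

\begin{proof}
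We first describe a single move. Suppose that $\sigma'$ is an arc from $A$ to $B$ which is disjoint from $\sigma$ and passes through one hole in $N$. Split that hole along $\sigma'$.

Collapse $A$ and $B$ to marked points, so that $\sigma\cup\sigma'$ is a circle through both. Push this circle off $A$ to one side and off $B$ to the other. There are two ways to do so, and they are mirror images in an annular neighborhood of the circle. Each gives a curve $v$ which crosses $\sigma$ once.

For one of the two choices, turning right from $\sigma$ onto $v$ leads backward around the annulus. For this choice $D_{v}(\sigma)$ is isotopic to $\sigma'$. As $v$ runs once along $\sigma$ and once along $\sigma'$, it runs once over the new handle. Thus one $N$-move takes $\sigma$ to $\sigma'$.

Now push a finger of $\sigma$ into $N$, next to $b$, and move $\sigma$ to a parallel arc $\sigma_{0}$ through $b$. In the sphere with only the three marked points $A,b,B$, the arcs $\sigma_{0}$ and $\sigma^{*}$ are isotopic. A generic isotopy crosses the other boundary circles of $Y$, also collapsed to points, one at a time. The arcs just before and just after a crossing can be made tangent at $b$ and otherwise disjoint in their interiors. We obtain a sequence of arcs $\sigma_{0},\sigma_{1},\dots,\sigma_{n}=\sigma^{*}$ through $b$ in which, up to isotopy, consecutive terms are related in this way.

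Suppose that the current arc agrees with $\sigma_{j}$ outside $N$, and crosses $N$ in a single chord with holes on both of its sides. This holds for $j=0$. The arc $\sigma_{j+1}$ enters and leaves $N$ on one side of the chord. Complete it inside $N$ by a disjoint chord passing through a hole on that side, and apply the move above. Since the hole is split, the hypothesis now holds for $j+1$.
\end{proof}

\subsection{Moving closed curves}

\begin{lemma}\label{Lemma:Loop}
Suppose that $Y$ is connected of genus one. Let $x\subset Y$ be an oriented non-separating simple closed curve, and let $x^{*}$ be another such curve passing through $b$. Then $N$-moves and isotopies take $x$ to an oriented curve which agrees with $x^{*}$ outside $N$ and crosses $N$ in a chord with holes on both sides.
\end{lemma}

\begin{proof}
Again we begin with a single move. Suppose that $x'$ meets $x$ transversely once and passes through one hole in $N$. Split that hole along $x'$ and put $v=D_{x}(x')$. Then $v$ runs once over the new handle, and
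\begin{equation*}
D_{v}(x)=D_{x}D_{x'}(x)=x'
\end{equation*}
as unoriented curves. Thus one $N$-move takes $x$ to $x'$.

Call two simple loops through $b$ \emph{neighbors} if they cross transversely at $b$ and meet nowhere else. We claim that any two non-separating simple loops through $b$ are joined, up to isotopy, by a chain of neighbors.

In the torus whose only marked point is $b$, this is the connectivity of the Farey graph. It remains to consider an isotopy which crosses one of the other boundary circles of $Y$. The loops before and after the crossing can be made tangent at $b$ and otherwise disjoint, with a thin region between them. The rest of the torus is an annulus. An arc across this annulus from $b$ to $b$ is a neighbor of both loops. This proves the claim.

Push a finger of $x$ into $N$, so that it agrees outside $N$ with a loop $x_{0}$ through $b$. Choose a chain of neighbors $x_{0},\dots,x_{n}=x^{*}$ with $n\geq 1$. Suppose that the current curve agrees with $x_{j}$ outside $N$ and crosses $N$ in a chord. The ends of this chord alternate on $\partial N$ with the two points of $x_{j+1}$. So we can complete $x_{j+1}$ inside $N$ by a chord which crosses the old one once and passes through a hole. Apply the move above and continue.

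It remains to correct the orientation. Whenever $v$ meets $x$ once, the algebraic intersection number of $x$ with $D_{v}(x)$ has a fixed sign. Hence moving to a neighbor and back reverses the orientation of the curve. Add these two moves if necessary.
\end{proof}

\subsection{Moving a pair of pants}

\begin{prop}\label{Prop:Separate}
Let $(X,\pi,\word)$ be a staircase diagram and let $1\leq i<2g$. After finitely many isotopy and stabilization moves, $\pi$ embeds $P_{i}\cup P_{i+1}$.
\end{prop}

\begin{proof}
Write $P=\pi(P_{i})$ and $H=\pi(H_{i})$. Let $Q$ be the closure of $\widehat{\Sigma}\setminus\pi(P_{i+1})$. This is a pair of pants which contains every hole. Near $H$, the surface $P$ lies in $Q$.

An $N$-move disjoint from $H$ is a stabilization move. It acts on $P$ and leaves $\pi(P_{i+1})$ fixed. So it suffices to move $P$ into $Q$ by such $N$-moves and isotopies, in such a way that $P\cap\partial Q=H$.\\

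\noindent\textbf{Case 1 ($H$ is two circles).} Cutting $\Sigma$ along $H$ gives a connected planar surface $Y$. Let $A$ and $B$ be the sides of the two circles which face $Q$. Then $P$ is a regular neighborhood in $Y$ of $A\cup\sigma\cup B$, for an arc $\sigma$ from $A$ to $B$.

Choose a hole $b$, a disk $N\subset Q$ around it, and an arc $\sigma^{*}\subset Q$ from $A$ to $B$ through $b$. Lemma \ref{Lemma:Arc} moves $\sigma$ into $Q$. Sliding the ends of $\sigma$ does not affect the isotopy class of the subsurface $P$, so an isotopy now puts $P$ in the required position.\\

\noindent\textbf{Case 2 ($H$ is one circle).} Cutting $\Sigma$ along $H$ gives a connected surface $Y$ of genus one. Let $A$ be the side of $H$ which faces $Q$. Let $x$ be one of the other boundary circles of $P$, and let $B$ be the side of $x$ on which $P$ lies. Since $\Sigma\setminus P$ is connected, $x$ is non-separating in $Y$.

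Choose a curve $x^{*}$ in the interior of $Q$ which passes through a hole and is parallel in $\widehat{\Sigma}$ to a circle of $\partial Q\setminus H$. It is also non-separating in $Y$. It cuts $Q$ into an annulus and a pair of pants containing $A$.

Apply Lemma \ref{Lemma:Loop}, with $N\subset Q$, orienting $x^{*}$ so that $B$ ends up facing $A$. Now $x$ cuts off a pair of pants $Q'\subset Q$ whose boundary contains $A$ and $B$. As $x$ has holes on both sides, $Q'$ contains a hole $b'$.

Cut $Y$ along $x$. The result is connected and planar, and in it $P$ is a regular neighborhood of $A\cup\sigma\cup B$ for some arc $\sigma$. Apply Lemma \ref{Lemma:Arc}, with a new disk $N\subset Q'$ around $b'$ and an arc $\sigma^{*}\subset Q'$ through $b'$. This moves $P$ into $Q'$, as in Case 1.
\end{proof}

\section{Genus two fibrations from arbitrary fibrations}\label{Sec:Alg}

Let $W$ be a Stein surface, given as a PALF by Theorem \ref{Thm:Exist}.

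\subsection{The algorithm}\hfill\\

\noindent\textbf{Step 1 (Preparing the fiber).} Stabilize the given PALF until its fiber has connected boundary and genus $g\geq 2$. Identify the fiber with the surface $F\subset S$ of Section \ref{Sec:Surface}, and let $c_{1},\dots,c_{m}$ be the vanishing cycles. Let $c_{m+1}$ be the circle of $H_{1}$ which is not contained in $F$, and put $\word=(c_{1},\dots,c_{m+1})$.\\

\noindent\textbf{Step 2 (The first diagram).} Take $X$ and $\pi$ from Proposition \ref{Prop:Start}, and form the diagram $(X,\pi,\word)$. Remove $c_{m+1}$ from the word by a transfer move.\\

\noindent\textbf{Step 3 (Straightening the last curve).} If the word is empty, stop. Otherwise write its last curve as
\begin{equation*}
\tau_{1}\circ\dots\circ\tau_{r}(u),
\end{equation*}
where $u$ is the circle of $H_{1}$ contained in $F$, and each $\tau_{j}$ is a positive or negative Dehn twist about a Lickorish curve. For $j=1,\dots,r$ in turn, choose $i$ so that $\tau_{j}$ is supported in $P_{i}\cup P_{i+1}$. Embed this union using Proposition \ref{Prop:Separate}, and recut by $\tau_{j}$.\\

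\noindent\textbf{Step 4 (Transferring the last curve).} Remove the last curve from the word by a transfer move, and return to Step 3.\\

The output is the PALF $X$ of the final diagram.

\subsection{Justification of the algorithm}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
The surface $S$ is $F$ with one 1-handle attached, and $c_{m+1}$ runs over that handle once. Hence $X(S;\word)$ is a stabilization of $X(F;c_{1},\dots,c_{m})$, and $X(S;\word)\simeq W$. The staircase of Step 2 is standard, so the first diagram presents $W$. By Proposition \ref{Prop:Moves}, so does every later diagram.

Since $\partial F$ is connected, the homologically non-trivial curves $c_{1},\dots,c_{m}$ are non-separating in $F$. The recutting moves in Step 3 act on them by diffeomorphisms of $F$, and the other moves do not change them. So the last curve of the word is always non-separating in $F$, and the expression required in Step 3 exists.

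The $r$ recutting moves apply $\tau_{r}^{-1}\circ\dots\circ\tau_{1}^{-1}$ to the word. This takes the last curve to $u$. After pushing it slightly into $P_{2}$, we can therefore perform the transfer in Step 4.

Step 3 preserves the length of the word and Step 4 lowers it by one. After $m$ rounds the word is empty, and the diagram presents its own PALF $X$. Thus $W\simeq X$. From Step 2 onward, the fiber of $X$ has changed only by splitting holes, so it has genus two.
\end{proof}

\begin{rmk}
The number two enters through the definition of a staircase. It is the least genus of a closed surface which contains a pair of pants with connected complement.
\end{rmk}

\subsection{Embedding in projective surfaces}

We use the following theorem of Auroux \cite{Auroux}: a relatively minimal genus two Lefschetz fibration over $S^{2}$ becomes isomorphic to a holomorphic one after fiber sum with sufficiently many copies of the rational genus two fibration with $20$ singular fibers.

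\begin{proof}[Proof of Corollary \ref{Cor:Embed}]
Present $W$ as a genus two PALF and fill in the holes of each fiber. This embeds $W$ in a Lefschetz fibration over $\disk^{2}$ with fiber $\widehat{\Sigma}$. Every mapping class of a closed surface is a product of right-handed Dehn twists, so the fibration extends over $S^{2}$.

Vanishing cycles which are null-homotopic in $\widehat{\Sigma}$ correspond to blow-ups. Hence we have a blow-up of a relatively minimal genus two fibration. Perform the fiber sums of Auroux's theorem along fibers disjoint from $W$. The result still contains $W$, and it is diffeomorphic to a blow-up of a compact complex surface fibered over $\mathbb{CP}^{1}$ by curves of genus two. Such a surface is projective.
\end{proof}

\end{document}
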